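\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,tikz-cd,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{prob}[thm]{Problem}
\newtheorem{constrInternal}[thm]{Construction}
\newenvironment{construction}[1]
 {\pushQED{\qed}\begin{constrInternal}[for Problem~\ref{#1}]}
 {\popQED\end{constrInternal}}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sa}{\mathbb{S}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Xf}{\mathcal{X}_{\mathrm f}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Psh}{\mathcal{P}}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Arg}{\mathrm{Arg}}
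\newcommand{\Ty}{\mathsf{Ty}}
\newcommand{\Tm}{\mathsf{Tm}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\Path}{\mathsf{Path}}
\newcommand{\Glue}{\mathsf{Glue}}
\newcommand{\Lift}{\mathsf{Lift}}
\newcommand{\U}{\mathsf{U}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\suc}{\mathsf{suc}}
\newcommand{\ML}{\Sigma_{\mathrm{ML}}}
\newcommand{\HoTT}{\Sigma_{\mathrm{HoTT}}}

\begin{document}

\title{Homotopy initiality and the conservativity of cubical type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Voevodsky's initiality conjecture says that the syntax of a type theory is its initial strict model. The intended models of homotopy type theory are not strict, and the theorems that bridge this gap have been proved one theory at a time.

In this work, we prove that the syntax of every \emph{admissible} signature is initial among homotopy-coherent models. Admissible signatures allow arbitrary judgement forms and binding operations, predicative universes, type formers with $\beta$- and $\eta$-rules, and inductive families. We deduce a general internal language theorem, and we show that every $\infty$-type theory has an internal language. As an application, we prove that the cubical type theory of Cohen, Coquand, Huber and M\"ortberg, with its computation rules for composition, has a model in every Grothendieck $\infty$-topos and is conservative over homotopy type theory.
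\end{abstract}

\maketitle

\section{Introduction}

Voevodsky wanted the semantics of type theories to rest on general theorems, from which the facts about a particular theory follow by specialisation. The first such theorem is initiality: the syntax generated by a system of rules is the initial C-system equipped with one operation for each rule. Ahrens, Emmenegger, North and Rijke \cite{AENR} proved that C-systems are equivalent to the more syntactic B-systems, and Uemura \cite{Uem23} proved initiality for a general class of rules.

Initiality interprets syntax in \emph{strict} models, where substitution is strictly functorial and computation rules are equalities. The models for which univalent type theory was designed are $\infty$-categories, where both hold only up to coherent homotopy. Passing between the two is the \emph{coherence problem}. It was formulated for general type theories by Nguyen and Uemura \cite{NU}, and it has been solved for particular ones.

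In the present work, we solve it for a general class of signatures, which we call admissible. We prove the following.
\begin{enumerate}
\item \emph{Homotopy initiality} (Theorem~\ref{thm:initiality}). The theory freely generated up to homotopy by an admissible signature is its ordinary syntactic category.
\item \emph{Internal languages} (Theorems~\ref{thm:language} and~\ref{thm:universal}). If this theory has path objects, then its strict models localise to the $\infty$-category of those coherent models in which identifications are paths. Every $\infty$-type theory arises in this way, from a signature without judgemental equations.
\item \emph{Conservativity} (Theorem~\ref{thm:cubical}). A type of homotopy type theory that is inhabited in cubical type theory is inhabited in homotopy type theory.
\end{enumerate}
The first two results fit into the following diagram, in which $\T_\Sigma$ is the syntactic category of a signature $\Sigma$ and $L\T_\Sigma$ is its localisation.
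\[
\begin{tikzcd}[column sep=4em]
\Mod(\T_\Sigma) \ar[d] & \Mod_\infty(\T_\Sigma) \ar[r,leftrightarrow,"\simeq","\text{\S\ref{ssec:initiality}}"'] & \text{coherent models of }\Sigma \\
\Mod(\T_\Sigma)[w^{-1}] \ar[r,leftrightarrow,"\simeq","\text{\S\ref{ssec:language}}"'] & \Mod_\infty(L\T_\Sigma) \ar[u,hook] &
\end{tikzcd}
\]

\subsection{Initial semantics up to homotopy}

A presentation can be read in two ways. Read strictly, $\langle a\mid a^2\rangle$ presents a group of order two. If the relation is read as a homotopy, it presents the loop space of the projective plane, which is not discrete. The strict group can be interpreted in every homotopy model of a presentation exactly when the two readings agree.

The same question arises for a system of inference rules, with the computation rules as relations. Our first theorem says that the two readings of an admissible signature agree. Some restriction is necessary: they disagree for the untyped $\lambda$-calculus (Example~\ref{eg:lambda}).

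\subsection{Earlier work}

\subsubsection{Coherence theorems}
Kapulkin and Lumsdaine \cite{KL18} conjectured that several type theories are internal languages of $\infty$-categories. The case of finite limits is treated in \cite{KS19,NU}, that of dependent products in \cite{Che25}, and that of univalent universes in \cite{Mar26,IL26}. Uemura \cite{Uem22} proved a coherence theorem for a particular theory by normalisation. We claim no novelty for these instances, whose conventions on universes differ from ours. Bocquet \cite{Boc20,Boc22} proposed a general approach, and our hypothesis on path objects is a form of his \emph{external univalence}.

The idea that a free $\infty$-model is discrete because it is a retract of a strict one is due to Nguyen and Uemura \cite{NU}, and is used again in \cite{IL26}. We apply it to the generic model of a theory, which allows us to treat a signature one entry at a time. The strict models come from Shulman's model toposes \cite{Shu19} and Voevodsky's universe construction \cite{Voe15}. Our treatment of inductive types is related to the algebraic fibrant replacements of Lumsdaine and Shulman \cite{LS20} and to Swan's identity types \cite{Swa16}. The comparison in \S\ref{ssec:language} follows the strategy of \cite{NU}; see also Henry \cite{Hen16}.

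\subsubsection{Cubical type theory}
Cubical type theory \cite{CCHM} gives computational meaning to univalence. It does so by adding an interval and many judgemental equalities, and to our knowledge it was open whether these prove new statements of homotopy type theory. Cubical models with the homotopy theory of spaces are known \cite{CS22,ACCRS,Sat25}. For conservativity one needs, in addition, a cubical model built from the syntax of homotopy type theory, and a comparison with that syntax. The comparison comes from homotopy initiality. The model comes from a new presentation of any $\infty$-topos, with a tiny De~Morgan interval, to which we apply the methods of \cite{OP18,LOPS}.

\subsection{About the present work}

In Section~\ref{sec:prelim} we define theories and admissible signatures. In Section~\ref{sec:strict} we prove homotopy initiality. In Section~\ref{sec:languages} we prove the internal language theorems, and in Section~\ref{sec:cubical} we treat cubical type theory.

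\subsubsection{Scope}
Admissible signatures do not include impredicative universes, nor judgemental equations between types such as those of cumulativity. Our universes are related by explicit lifting, as in Agda. The cubical type theory we treat has no higher inductive types.

\subsubsection{Foundations}
We work in ZFC with arbitrarily large inaccessible cardinals. Ordinary categories are regarded as $\infty$-categories with discrete mapping spaces, and $\Psh(\C)$ denotes the $\infty$-category of presheaves of spaces on $\C$. The syntax of a type theory is taken in its algebraic form, that is, as the initial strict model.

\section{Preliminaries: theories and signatures}\label{sec:prelim}

In this section we fix what is meant by a type theory (\S\ref{ssec:theories}) and by a presentation of one (\S\ref{ssec:signatures}).

\subsection{Theories and their models}\label{ssec:theories}

\begin{defi}
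A \define{theory} is an $\infty$-category $\T$ with a class of \define{display} maps and a subclass of \define{representable} maps, such that
\begin{enumerate}
\item $\T$ has a terminal object, and every map into it is display;
\item both classes contain the equivalences and are closed under composition;
\item display maps have pullbacks along all maps, and both classes are stable under pullback;
\item if $r\colon A\to\Gamma$ is representable and $B\to A$ is display, then the pushforward $r_*B\to\Gamma$ exists and is display.
\end{enumerate}
A \define{morphism} is a functor preserving this structure. A theory is \define{strict} if its mapping spaces are discrete, and \define{saturated} if all its maps are display.
\end{defi}

A display map $A\to\Gamma$ is a judgement with hypotheses $\Gamma$, and its sections are the derivations of this judgement. The representable judgements are those whose variables may be bound. The saturated theories are the \emph{$\infty$-type theories} of \cite{NU}.

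\begin{exa}\label{eg:yoneda}
We regard an $\infty$-topos as a large theory in which all maps are representable. The Yoneda embedding $y\colon\T\to\Psh(\T)$ is then a morphism, since it preserves the limits and pushforwards that exist in $\T$.
\end{exa}

\begin{defi}
A \define{model} of $\T$ is a functor from $\T$ to spaces that preserves the terminal object and pullbacks of display maps. Models form an $\infty$-category $\Mod_\infty(\T)$. The set-valued, or \define{strict}, models form a category $\Mod(\T)$.
\end{defi}

For saturated $\Sa$, Nguyen and Uemura \cite{NU} identify $\Mod_\infty(\Sa)$ with the $\infty$-category of \emph{democratic natural models}. Such a model is an $\infty$-category $\C$ with a terminal object, together with a morphism $\Sa\to\Psh(\C)$ that sends representable maps to representable maps of presheaves. Every object of $\C$ is required to be an iterated context extension of the terminal object.

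\begin{exa}[B-systems]
Let $\T$ be freely generated by one representable map $\Tm\to\Ty$, with polynomial functor $P$. By \cite{Uem23,AENR}, a strict model $M$ is the same thing as a B-system, with $B_n=M(P^n1)$ and $\tilde B_{n+1}=M(P^n\Tm)$. Strict models of richer theories should be thought of as B-systems with further structure.
\end{exa}

A theory can be encoded as an $\infty$-category with marked arrows, terminal objects, pullback squares and pushforward diagrams. Each axiom then says that this structure is local with respect to a map between finite such structures. Hence, as in \cite{NU} for saturated theories, small theories form a compactly generated $\infty$-category, whose filtered colimits are computed on underlying $\infty$-categories. In particular, a finite diagram with prescribed markings can be freely adjoined to a theory.

\subsection{Admissible signatures}\label{ssec:signatures}

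We first describe the data that specify an inductive family.

\begin{defi}
An \define{inductive specification} in $\T$ consists of
\begin{itemize}
\item a display map $J\to P$, of \emph{indices} over \emph{parameters};
\item finitely many display maps $C_j\to P$, with maps $s_j\colon C_j\to J$ over $P$;
\item for each $j$, finitely many representable maps $r_{jl}\colon D_{jl}\to C_j$, with maps $t_{jl}\colon D_{jl}\to J$ over $P$.
\end{itemize}
For a display map $X\to J$, let $\Arg_jX$ be the product over $C_j$ of the objects $(r_{jl})_*t_{jl}^*X$. An \define{algebra} is a display map $X\to J$ with maps $k_j\colon\Arg_jX\to X$ over $s_j$. Algebras form an $\infty$-category, and can be pulled back along any map $\Theta\to P$.
\end{defi}

Thus the constructor $k_j$ takes a non-recursive argument in $C_j$, and families of recursive arguments indexed by the $D_{jl}$.

In the next definition, each generating display map, or \emph{sort}, has a level $i\in\N$. The display maps \define{of level $i$} form the least class that contains the equivalences and the sorts of level at most $i$, and that is closed under composition, pullback, and pushforward along its representable members.

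\begin{defi}\label{def:signature}
An \define{admissible signature} $\Sigma$ is a well-ordered sequence of entries. It generates a theory $\T_\Sigma$: we start from the initial theory, freely adjoin each entry to the theory generated by its predecessors, and take colimits at limit stages. There are six kinds of entries.
\begin{enumerate}
\item A \define{sort}: a display or representable map $S\to\Gamma$ of a chosen level, for a given object $\Gamma$.
\item An \define{operation}: a section of a given display map.
\item A \define{universe} of level $i$: a sort $\Ty\to1$ of level $i+1$ and a representable sort $\Tm\to\Ty$ of level $i$.
\item A \define{type former}: for a given universe of level $i$ and a given display map $X\to\Delta$ of level $i$, a pullback square
\[
\begin{tikzcd}[row sep=1.5em]
X \ar[r]\ar[d] & \Tm \ar[d]\\ \Delta \ar[r] & \Ty.
\end{tikzcd}
\]
\item An \define{inductive sort}: for a given specification whose display maps have level $i$, a sort $S\to J$ of level $i$ with an algebra structure.
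\item A \define{recursor}: for a given inductive sort $S$, a given map $\Theta\to P$, and a given morphism of algebras $\pi\colon B\to\Theta^*S$ that is a display map, a section of $\pi$ in the $\infty$-category of algebras.
\end{enumerate}
\end{defi}

A recursor consists of a section $e$ of $\pi$ and, for each $j$, a homotopy $e\circ k_j\simeq k_j\circ\Arg_je$ over $\Theta^*S$. These homotopies are its computation rules.

By construction, $\Map(\T_\Sigma,\Sa)$ is the space of \define{interpretations} of $\Sigma$ in $\Sa$: one chooses the data of each entry, and no further coherence is asked for. The display maps of $\T_\Sigma$ are generated from the sorts and equivalences by composition, pullback and pushforward.

The same construction, carried out among strict theories, gives the usual \define{syntactic category} of $\Sigma$, in which the computation rules are judgemental equalities. It is the reflection of $\T_\Sigma$ into strict theories.

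\begin{exa}[Martin-L\"of type theory]\label{eg:ml}
The signature $\ML$ has a universe $\Tm_i\to\Ty_i$ of level $i$ for each $i\in\N$. Its type formers are given by the identifications
\[
\begin{aligned}
\Tm_i(\Pi AB)&\simeq\textstyle\prod_{a:\Tm_iA}\Tm_i(Ba), & \Tm_i(\Sigma AB)&\simeq\textstyle\sum_{a:\Tm_iA}\Tm_i(Ba),\\
\Tm_{i+1}(\Lift A)&\simeq\Tm_iA, & \Tm_{i+1}(\U_i)&\simeq\Ty_i,
\end{aligned}
\]
together with $\Tm_i(\mathbf 1)\simeq1$. Read strictly, these are the usual rules with $\beta$ and $\eta$. The signature also has inductive sorts $\Id_i$ and $\mathsf N$ for identifications and natural numbers, each with a type former and with recursors for motives in every $\Ty_j$. For $\Id_i$, the parameters are $\Ty_i$, the indices are $\Tm_i\times_{\Ty_i}\Tm_i$, and the only constructor $\refl$ lies over the diagonal.

The signature $\HoTT$ adds function extensionality and univalence. Each is an operation asserting that the canonical map is an equivalence.
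\end{exa}

Sums, W-types and other inductive families are added in the same way. For a higher inductive type, the point constructors form an inductive sort. The path constructors and their propositional computation rules are operations, and the path methods are part of $\Theta$.

\section{From coherent models to strict models}\label{sec:strict}

In this section we prove homotopy initiality. We recall model toposes in \S\ref{ssec:toposes} and prepare the treatment of inductive sorts in \S\ref{ssec:free}. In \S\ref{ssec:strictify} we strictify an arbitrary interpretation, and in \S\ref{ssec:initiality} we apply this to the generic one.

\subsection{Model toposes}\label{ssec:toposes}

By a \define{model topos} we mean a left exact Bousfield localisation $\X$ of the injective model structure on simplicial presheaves on a small simplicial category. We write $\gamma\colon\X\to\E$ for the functor to the $\infty$-topos it presents.

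A map is \define{$\kappa$-small} if it is relatively $\kappa$-presentable. For sufficiently large inaccessible $\kappa$, these maps are closed under composition, pullback, pushforward and W-types, and they include the monomorphisms and the map $\Omega\to1$ from the subobject classifier.

\begin{thm}[Shulman \cite{Shu19}]\label{thm:shulman}
Every Grothendieck $\infty$-topos is presented by a model topos. A model topos is a right proper simplicial model category on a Grothendieck topos, whose cofibrations are the monomorphisms. For every sufficiently large inaccessible $\kappa$, it has a $\kappa$-small fibration $\tilde V\to V$ with $V$ fibrant, such that
\begin{enumerate}
\item every $\kappa$-small fibration $X\to\Delta$ is a pullback of $\tilde V\to V$, and any such pullback square given over a subobject of $\Delta$ extends to $\Delta$;
\item $\tilde V\to V$ is univalent: for $Z$ in $\E$, the map from $\Map(Z,\gamma V)$ to the core of $\E_{/Z}$ is a monomorphism.
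\end{enumerate}
\end{thm}

The fibrant objects of $\X$ form a strict theory $\Xf$, whose display maps and representable maps are the fibrations. The functor $\gamma\colon\Xf\to\E$ is a morphism, because pullback along a fibration is a left Quillen functor between slices. Since all objects are cofibrant, we have the following fact, which we use throughout.
\begin{equation}\label{eq:represent}
\text{For a fibration $p$, every section of $\gamma p$ is homotopic to a strict section of $p$.}
\end{equation}

\subsection{Free algebras}\label{ssec:free}

Fix an inductive specification in $\Xf$ whose display maps are $\kappa$-small.

\begin{defi}
A strict algebra $S$ is \define{free} if, for every $\Theta\to P$, every strict morphism of algebras $B\to\Theta^*S$ that is a trivial fibration has a section that is a strict morphism of algebras.
\end{defi}

\begin{prob}\label{prob:free}
Given a strict algebra $S^0$ that is $\kappa$-small over $J$, to construct a free algebra $S$, also $\kappa$-small over $J$, and a strict morphism $\varepsilon\colon S\to S^0$ that is a trivial fibration.
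\end{prob}

\begin{construction}{prob:free}\label{constr:free}
We work in the extensional type theory of the topos $\X_{/P}$. Write $Y^+=\sum_{\varphi:\Omega}(\varphi\to Y)$ for the type of partial elements of $Y$. A map is a trivial fibration if and only if its fibres $Y$ admit, uniformly, an operation $Y^+\to Y$ that extends partial elements. A type of the form $Y^+$ always admits one.

Define the family $S(x)$, for $x:S^0$, as the initial solution of
\[
S(x)\;\cong\;\Big(\sum_j\ \sum_{y:\Arg_jS}\big(k_j(\Arg_j\varepsilon\,(y))=x\big)\Big)^{+},
\]
where $\varepsilon$ is the projection from the total type. This is an indexed W-type, so it exists \cite{GH04} and is $\kappa$-small. The map $\varepsilon$ is a trivial fibration. Let $k_j(y)$ be the total element $(j,y)$. Then $\varepsilon$ is a strict morphism, and the $k_j$ are monomorphisms with disjoint images.

Given $B\to\Theta^*S$, we define a section $\sigma$ by recursion on $z=(\varphi,u):S(x)$. If $\varphi$ holds, then $z=k_j(y)$ for a unique pair $(j,y)$, and the components of $y$ are subtrees of $z$. Thus $k_j(\Arg_j\sigma\,(y))$ is a partial element of the fibre of $B$ over $z$, defined on $\varphi$. Let $\sigma(z)$ be its extension. Then $\sigma\circ k_j=k_j\circ\Arg_j\sigma$.
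\end{construction}

\begin{lem}\label{lem:recursor}
Let $S$ be free, let $\Theta\to P$ be a map in $\Xf$, and let $\pi\colon B\to\Theta^*S$ be a strict morphism of algebras that is a fibration. Every section of $\gamma\pi$ in the $\infty$-category of algebras in $\E$ is equivalent to the image of a strict one.
\end{lem}

\begin{proof}
Represent the underlying section by a strict one, and factor it as a trivial cofibration $\iota\colon\Theta^*S\to B'$ followed by a fibration $q\colon B'\to B$. In $\E$, transport the algebra structure along the equivalence $\iota$. Then $q$ becomes a morphism of algebras, and $q\iota$ is the given section.

An algebra structure on $B'$, together with the structure of a morphism on $q$, is a family of sections of the pullbacks of $q$ along the maps $\Arg_jB'\to\Arg_jB\to B$. By~\eqref{eq:represent}, we can therefore make $B'$ a strict algebra and $q$ a strict morphism without changing their images in $\E$.

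Now $\pi q$ is a trivial fibration, so it has a strict algebra section $\sigma$. As $\pi q$ is an equivalence of algebras in $\E$, its sections form a contractible space. Hence $\sigma\simeq\iota$ as sections, and $q\sigma$ is equivalent to the given section.
\end{proof}

\subsection{Strictification}\label{ssec:strictify}

\begin{prob}\label{prob:strictify}
Given an admissible signature $\Sigma$ and a morphism $F\colon\T_\Sigma\to\E$, to construct a morphism $G\colon\T_\Sigma\to\Xf$ and an equivalence $\gamma G\simeq F$.
\end{prob}

\begin{construction}{prob:strictify}\label{constr:strictify}
We first choose inaccessibles $\kappa_0<\kappa_1<\cdots$, with universes $\tilde V_i\to V_i$ as in Theorem~\ref{thm:shulman}. Take $\kappa_0$ so large that $Fp$ is presented by a $\kappa_0$-small fibration for every display map $p$. Suppose $\kappa_i$ is chosen. For each universe of level $i$ in $\Sigma$, present the map $F\Ty\to\gamma V_i$ that classifies $F\Tm$ by a fibration
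\[
q\colon\Ty^\flat\to V_i .
\]
Take $\kappa_{i+1}$ so large that all the objects $\Ty^\flat$ are $\kappa_{i+1}$-small.

We now construct $G$ and the equivalence by recursion on $\Sigma$. Sorts of level $i$ are sent to $\kappa_i$-small maps, and hence so are all display maps of level $i$. By the universal property of an entry, it suffices at a successor stage to find strict data whose image in $\E$ is equivalent to the data given by $F$.
\begin{enumerate}
\item \emph{Sorts.} The map $FS\to F\Gamma\simeq\gamma G\Gamma$ is classified by a map to $\gamma V_0$. Represent this by a strict map $G\Gamma\to V_0$, and let $GS$ be the pullback of $\tilde V_0$.
\item \emph{Operations.} Use~\eqref{eq:represent}.
\item \emph{Universes.} Let $G\Ty=\Ty^\flat$ and $G\Tm=q^*\tilde V_i$.
\item \emph{Type formers.} The fibration $GX\to G\Delta$ is $\kappa_i$-small, so it is the pullback of $\tilde V_i$ along some $\chi\colon G\Delta\to V_i$. By univalence of $V_i$, the space of pullback squares in $\E$ from this fibration to $G\Tm\to G\Ty$ is the space of lifts of $\chi$ through $q$. By~\eqref{eq:represent}, applied to $\chi^*q$, the lift given by $F$ is represented by a strict lift. This is a strict pullback square.
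\item \emph{Inductive sorts.} Steps (1) and (2) give a strict algebra $S^0$ presenting $FS$. Let $GS$ be the free algebra of Construction~\ref{constr:free}, with $\kappa=\kappa_i$. It is equivalent to $S^0$ as an algebra in $\E$.
\item \emph{Recursors.} Use Lemma~\ref{lem:recursor}.
\end{enumerate}
At a limit stage, the space of pairs $(G,\gamma G\simeq F)$ is the limit of the earlier spaces, so the choices already made assemble.
\end{construction}

\subsection{Homotopy initiality}\label{ssec:initiality}

\begin{thm}\label{thm:initiality}
For every admissible signature $\Sigma$, the theory $\T_\Sigma$ is strict, and is therefore the syntactic category of $\Sigma$. Consequently:
\begin{enumerate}
\item for every theory $\Sa$, strict or not, the space of morphisms from the syntactic category to $\Sa$ is the space of interpretations of $\Sigma$ in $\Sa$;
\item the term model, which sends each judgement to its set of closed derivations, is initial in $\Mod_\infty(\T_\Sigma)$.
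\end{enumerate}
\end{thm}

\begin{proof}
Apply Construction~\ref{constr:strictify} to the Yoneda embedding $y\colon\T_\Sigma\to\Psh(\T_\Sigma)$. For objects $\Gamma$ and $\Delta$, the composite
\[
\Map(\Gamma,\Delta)\longrightarrow\X(G\Gamma,G\Delta)\longrightarrow\Map(\gamma G\Gamma,\gamma G\Delta)\simeq\Map(y\Gamma,y\Delta)
\]
is an equivalence. Thus $\Map(\Gamma,\Delta)$ is a retract of a set, and is discrete. Claim (1) is now the definition of $\T_\Sigma$. For (2), the initial model is $\Map(1,-)$, by the Yoneda lemma.
\end{proof}

The theorem applies to every initial segment of $\Sigma$. The entries of an admissible signature can therefore be read as ordinary declarations, type-checked with judgemental equality.

\begin{exa}[The untyped $\lambda$-calculus]\label{eg:lambda}
Let $\T$ be freely generated by a representable sort $D\to1$, operations $\mathsf{lam}\colon D^D\to D$ and $\mathsf{app}\colon D\times D\to D$, and a homotopy $\mathsf{app}(\mathsf{lam}\,f,x)\simeq fx$. Then $\T$ is not strict, although its only rule has no overlaps.

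Indeed, let $\Lambda(n)$ be the category of $\lambda$-terms in $n$ variables and of reductions modulo permutation \cite{Lev80}. Substitution, abstraction and application are functors, and $\beta$ is a natural transformation \cite{Hir13}. The nerves of the $\Lambda(n)$ thus interpret $\T$ in presheaves on an $\infty$-category of contexts.

The term $\Omega=(\lambda x.xx)(\lambda x.xx)$ reduces only to itself, and its endomorphisms form the monoid $\N$. In $\Lambda(0)$ all maps are epimorphisms and all spans complete to commutative squares \cite{Lev80}. So the reductions from any term convertible to $\Omega$ into $\Omega$ form a directed preorder. By Quillen's Theorem~A, the component of $\Omega$ has the homotopy type of a circle. The $\beta$-homotopy at $\Omega$ is its generator, and hence is a non-trivial loop in $\T$.
\end{exa}

\section{Equivalence between strict and coherent models}\label{sec:languages}

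Theorem~\ref{thm:initiality} does not relate the identity types of a theory to the paths in its models. In this section we add that relation. We introduce path objects in \S\ref{ssec:paths} and prove the internal language theorem in \S\ref{ssec:language}. In \S\ref{ssec:universal} we show that it reaches every $\infty$-type theory.

\subsection{Theories with path objects}\label{ssec:paths}

A \emph{path category} \cite{BM18} is a category of fibrant objects in which the weak equivalences satisfy two-out-of-six and every trivial fibration has a section.

\begin{defi}
A strict theory $\T$ \define{has path objects} if it is equipped with a class $W$ of weak equivalences that makes it a path category whose fibrations are the display maps, and pushforwards preserve trivial fibrations between display maps.
\end{defi}

We write $A\to P_\Gamma A\to A\times_\Gamma A$ for a path object of a display map $A\to\Gamma$, and $\ell\colon\T\to L\T$ for the localisation at $W$.

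\begin{exa}\label{eg:paths}
Let $\Sigma$ be an admissible extension of $\ML$ with function extensionality, in which every additional sort has a type former. Every sort is then a pullback of some $\Tm_i\to\Ty_i$. By means of $\Sigma$, $\Pi$ and $\Lift$, so is every display map. Thus $\T_\Sigma$ is the usual category of contexts. Identity types make it a path category, with the homotopy equivalences as $W$, and function extensionality says that pushforwards preserve trivial fibrations \cite{GG08,Shu15}. In particular, $\T_{\HoTT}$ has path objects.
\end{exa}

We use the following facts, from \cite[\S\S7.5--7.6]{Cis19} and \cite[\S2]{BM18}.
\begin{enumerate}
\item[(F1)] The localisation $L\C$ of a category of fibrant objects has finite limits. The functor $\C\to L\C$ is universal among functors to $\infty$-categories with finite limits that invert weak equivalences and preserve the terminal object and pullbacks of fibrations. The category of fibrations over $\Gamma$ localises to the slice of $L\C$ over $\Gamma$.
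\item[(F2)] Such a functor $H$ is the localisation if it inverts only the weak equivalences, and every map $Y\to HX$ is equivalent over $HX$ to the image of a map $X'\to X$.
\item[(F3)] In a path category, homotopy does not depend on the choice of path objects, the weak equivalences are the homotopy equivalences, and the homotopy category is the quotient by homotopy. A square with a weak equivalence on the left and a fibration on the right has a filler whose lower triangle commutes and whose upper triangle commutes up to fibrewise homotopy.
\end{enumerate}

\begin{lem}\label{lem:LT}
Let $\T$ have path objects.
\begin{enumerate}
\item For a display map $p$, every section of $\ell p$ is homotopic to the image of a section of $p$. Every map of $L\T$ is equivalent to the image of a display map.
\item $L\T$ is a saturated theory, whose representable maps are those equivalent to images of representable maps. For saturated $\Sa$, the morphisms $L\T\to\Sa$ are the morphisms $\T\to\Sa$ that invert $W$.
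\end{enumerate}
\end{lem}

\begin{proof}
(1) Apply (F1) and (F3) to the path category of display maps over the codomain of $p$. The second claim follows from (F3) and the factorisation of a map into a weak equivalence and a fibration.

(2) Every map $\ell\Delta\to\ell\Gamma$ comes from $\T$, so the proposed class is closed under pullback and composition. For representable $r\colon A\to\Gamma$, the functors $r^*\dashv r_*$ between display maps over $\Gamma$ and over $A$ preserve weak equivalences, by Brown's lemma. They therefore induce an adjunction between the localisations, which are slices of $L\T$. So $L\T$ has the required pushforwards, and $\ell$ preserves them. Every pushforward in $L\T$ is equivalent to the image of one in $\T$, and the universal property follows from (F1).
\end{proof}

\begin{defi}
Let $\T_\Sigma$ have path objects, and choose one for each sort $S\to\Gamma$. An interpretation of $\Sigma$ is \define{complete} if it inverts each of the maps $S\to P_\Gamma S$.
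\end{defi}

For $\HoTT$, completeness says that identity types are interpreted as diagonals.

\begin{lem}\label{lem:complete}
An interpretation $F$ of $\Sigma$ in a saturated theory is complete if and only if it inverts $W$. Hence $L\T_\Sigma$ is the saturated theory freely generated by a complete interpretation of $\Sigma$.
\end{lem}

\begin{proof}
Let $F$ be complete. Write $W'$ for the class of weak equivalences inverted by $F$. It satisfies two-out-of-three and is stable under pullback along display maps. Call a display map \emph{good} if it has a path object whose reflexivity map is in $W'$. Sorts and isomorphisms are good, and good maps are closed under pullback and pushforward. We show that they are closed under composition.

Let $A\to B$ and $B\to\Gamma$ be good, and put $Q=A\times_BP_\Gamma B\times_BA$. The map $\rho\colon A\times_BA\to Q$ induced by reflexivity is in $W'$. By (F3) there is a map $v\colon Q\to A\times_BA$, over the first factor $A$, with a fibrewise homotopy from the identity to $v\rho$. The projection $A\times_BA\to A$ is good, so $F(v\rho)$ is homotopic to the identity. Hence $v\in W'$.

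Let $P=v^*P_BA$, which is displayed over $Q$ and hence over $A\times_\Gamma A$. Its first projection is the composite $P\to P_BA\to A$ of two maps in $W'$. Restricting $\rho$ and the homotopy to the diagonal gives a section $A\to P$ of this projection that lies over the diagonal of $A$. So $P$ shows that $A\to\Gamma$ is good.

Thus all display maps are good. It follows that $F$ identifies homotopic maps, and so inverts $W$. The converse is immediate. The last claim follows from Theorem~\ref{thm:initiality} and Lemma~\ref{lem:LT}.
\end{proof}

\subsection{The internal language theorem}\label{ssec:language}

Let $\T$ have path objects. The following weak equivalences generalise those of \cite{KL18}.

\begin{defi}
A map $f\colon M\to N$ of strict models is a \define{weak equivalence} if, for every display map $A\to\Gamma$, every $m\in M(\Gamma)$ and every $n\in N(A)$ over $fm$, there are an $a\in M(A)$ over $m$ and an element of $N(P_\Gamma A)$ over $(fa,n)$. We write $w$ for the class of these maps.

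A map $M\to N$ of arbitrary models is a \define{trivial fibration} if
\[
M(A)\to M(\Gamma)\times_{N(\Gamma)}N(A)
\]
is surjective on components for every display map $A\to\Gamma$.
\end{defi}

By (F1), $\Mod_\infty(L\T)$ is the full subcategory of $\Mod_\infty(\T)$ on the models that invert $W$. We call these models \define{complete}. They are reflective, with reflector $R$, and closed under filtered colimits.

Write $h_\Gamma=\T(\Gamma,-)$, so that $Rh_\Gamma=L\T(\ell\Gamma,\ell-)$. Trivial fibrations are the maps with the right lifting property against the maps $h_\Gamma\to h_A$, for $A\to\Gamma$ display. A \define{relative cell complex} is a transfinite composite of pushouts of these maps in $\Mod_\infty(\T)$. A \define{cell complex} is a relative cell complex on the initial model.

\begin{lem}\label{lem:cells}
Let $M$ be a cell complex.
\begin{enumerate}
\item $M$ is strict, and the unit $M\to RM$ is a trivial fibration.
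\item If $M\to N$ is a trivial fibration with $N$ complete, then $RM\to N$ is an equivalence.
\item A map $f$ of cell complexes is a weak equivalence if and only if $Rf$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The pushout of $h_\Gamma\to h_A$ along $h_\Gamma\to h_\Delta$ is $h_{\Delta\times_\Gamma A}$, because models preserve this pullback. Pushouts commute with filtered colimits, so by induction $M$ is a filtered colimit of models $h_\Delta$. In particular it is strict. For $h_\Delta$, the unit is a trivial fibration by Lemma~\ref{lem:LT}(1). This property is preserved by filtered colimits.

(2) We first note that a trivial fibration $N'\to N$ of complete models is an equivalence. By Lemma~\ref{lem:LT}(1), it has the lifting property for every map of $L\T$, including the diagonals $Z\to Z^{S^n}$ for $n\ge-1$. This says that the fibres of $N'(Z)\to N(Z)$ are weakly contractible.

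Now every point of $RM(\Gamma)$ lifts to $M(\Gamma)$, by (1). So $RM\to N$ inherits the lifting property from $M\to N$.

(3) Let $f\colon M\to N$. Apply (1) to $A\to\Gamma$ and to $P_\Gamma A\to A\times_\Gamma A$. We find that the components of the fibre of $RN(A)$ over the image of $n_0\in N(\Gamma)$ are the elements of $N(A)$ over $n_0$, modulo the relation given by $N(P_\Gamma A)$. The same holds for $M$. So $f$ is a weak equivalence if and only if $Rf$ is a trivial fibration, that is, an equivalence.
\end{proof}

\begin{thm}\label{thm:language}
If $\T$ has path objects, then $\Mod(\T)[w^{-1}]\simeq\Mod_\infty(L\T)$. In particular, if $\Sigma$ is admissible and $\T_\Sigma$ has path objects, then the strict models of $\Sigma$ localise to the $\infty$-category of complete democratic natural models of $\Sigma$.
\end{thm}

\begin{proof}
Let $\mathbf{Cell}$ be the category of cell complexes, with the relative cell complexes as cofibrations and with $w$ as weak equivalences. Pushouts along cofibrations exist in $\mathbf{Cell}$, and $R$ preserves them. By Lemma~\ref{lem:cells}(3), trivial cofibrations are therefore stable under pushout. The small object argument factors every map as a cofibration followed by a trivial fibration, and trivial fibrations are weak equivalences. So $\mathbf{Cell}$ is a category of cofibrant objects.

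Let $M$ be a cell complex, and let $RM\to N$ be a map of complete models. Factor $M\to N$ in $\Mod_\infty(\T)$ as a relative cell complex $M\to M'$ followed by a trivial fibration. Then $RM'\simeq N$ under $RM$, by Lemma~\ref{lem:cells}(2). By the dual of (F2), the functor $R$ exhibits $\Mod_\infty(L\T)$ as the localisation of $\mathbf{Cell}$.

Finally, the small object argument in $\Mod(\T)$ gives a functor $Q\colon\Mod(\T)\to\mathbf{Cell}$ with a natural trivial fibration $QM\to M$. Lifting elements and paths along these trivial fibrations shows that $Q$ preserves weak equivalences. So $Q$ and the inclusion of $\mathbf{Cell}$ induce inverse equivalences between the localisations. The last claim follows from Lemma~\ref{lem:complete} and \cite{NU}.
\end{proof}

By Example~\ref{eg:paths}, the theorem applies, with no further verification, to every admissible extension of $\HoTT$ by types and operations.

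\subsection{Every $\infty$-type theory has an internal language}\label{ssec:universal}

\begin{thm}\label{thm:universal}
Let $\Sa$ be a small saturated theory.
\begin{enumerate}
\item There is a signature $\Sigma$, consisting only of sorts and operations, such that $\T_\Sigma$ has path objects and $L\T_\Sigma\simeq\Sa$.
\item Suppose that $\Sa$ is obtained from $L\T_{\Sigma_0}$ by freely adjoining maps and homotopies, where $\Sigma_0$ is admissible and $\T_{\Sigma_0}$ has path objects. Then one can take for $\Sigma$ an extension of $\Sigma_0$ by operations alone.
\end{enumerate}
In both cases, $\Mod_\infty(\Sa)$ is the localisation of the category of strict models of $\Sigma$.
\end{thm}

\begin{proof}
Consider two conditions on a morphism $F\colon\T_\Sigma\to\Sa$.
\begin{enumerate}
\item[(a)] For each display map $p$, every section of $Fp$ is homotopic to the image of a section of $p$.
\item[(b)] Every map $Z\to F\Gamma$ is equivalent over $F\Gamma$ to the image of a display map, which can be chosen representable if $Z\to F\Gamma$ is.
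\end{enumerate}
Suppose that they hold. The theory $\T_\Sigma$ is strict by Theorem~\ref{thm:initiality}. Let $W$ consist of the maps inverted by $F$. Trivial fibrations are stable under pullback and pushforward, since $F$ preserves these, and they have sections by (a). By (b), the diagonal of $FA$ is the image of a display map $P\to A\times A$. By (a), the diagonal of $A$ lifts to a weak equivalence $A\to P$. So $\T_\Sigma$ has path objects. By (b) and (F2), $F$ induces an equivalence of theories $L\T_\Sigma\simeq\Sa$. It remains to arrange (a) and (b).

(1) Proceed in $\omega$ rounds. In each round, adjoin an operation for every instance of (a) and a sort for every instance of (b), and extend $F$ by the given data. Every display map of the resulting theory occurs at a finite round.

(2) Adjoin only operations, so that (a) holds. Call a map \emph{displayed} if it is equivalent over its codomain to the image of a display map. By (a), every map $F\Delta\to F\Gamma$ comes from $\T_\Sigma$. Hence displayed maps are closed under composition and under pullback along such maps.

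The diagonal of the image of each sort is displayed, by the path objects of $\Sigma_0$. This property passes to pullbacks and pushforwards. It also passes to a composite $A\to B\to\Gamma$, whose diagonal is that of $A\to B$ followed by a pullback of that of $B\to\Gamma$. So it holds for all display maps. Factoring a map through its graph, we see that every map $F\Delta\to F\Gamma$ is displayed.

The full subcategory of $\Sa$ on the objects $F\Gamma$ is therefore a saturated theory, with the images of representable maps as representable maps. It receives $L\T_{\Sigma_0}$ and all the adjoined maps and homotopies. By the universal property of $\Sa$, it is all of $\Sa$, with the same representable maps. This is (b).
\end{proof}

\section{Conservativity of cubical type theory}\label{sec:cubical}

In this section we compare cubical type theory with $\HoTT$. We describe it in \S\ref{ssec:ctt}, construct an interval in \S\ref{ssec:interval} and universes in \S\ref{ssec:universes}, and assemble the model in \S\ref{ssec:model}.

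\subsection{Cubical type theory}\label{ssec:ctt}

By \define{cubical type theory} we mean the theory of \cite{CCHM}, including its identity types and without higher inductive types, with the universes arranged as in Example~\ref{eg:ml}. It has a De~Morgan interval, face formulas, systems, path types, glue types, and an operation of composition. Its identity types have a judgemental computation rule, and it proves function extensionality and univalence. There is thus a translation of $\HoTT$ into it.

In a topos with a De~Morgan algebra $\I$, a \define{box} in a family $X\to\Delta$ consists of a line $p\colon\I\to\Delta$, a proposition $\varphi$, a section $u$ of $X$ along $p$ defined on $\varphi$, and an element $u_0:X(p0)$ extending $u(0)$. A \define{filler} is a section along $p$ that extends $u$ and $u_0$. A \define{composition structure} assigns to each box an element of $X(p1)$ extending $u(1)$. By means of connections, a composition structure yields fillers whose values at $1$ are the given composites.

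We need only the following features of the computation rules for composition. They are verified in \cite{CCHM}; see \cite{OP18} for the corresponding arguments in the internal language of a topos.
\begin{enumerate}
\item[(C1)] For $\Pi$, $\Sigma$, $\mathbf1$, $\Lift$, $\Path$, $\Id$ and $\Glue$, the right-hand side of the rule defines a composition structure on the family of elements, from the composition structures of the arguments. For $\Lift$ it is the structure of the argument.
\item[(C2)] For $\Glue\,[\varphi\mapsto(T,e)]\,A$, this structure agrees with that of $T$ along lines on which $\varphi$ holds throughout.
\item[(C3)] For $\U_i$, the right-hand side defines a composition structure on $\Ty_i$ by means of $\Glue$.
\item[(C4)] For $\mathsf N$, the rules say that composition commutes with $0$ and $\suc$.
\end{enumerate}

\subsection{A tiny interval in every $\infty$-topos}\label{ssec:interval}

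\begin{prob}\label{prob:interval}
For a Grothendieck $\infty$-topos $\E$, to construct a model topos $\X$ presenting it, with a De~Morgan algebra $\I$ such that
\begin{enumerate}
\item[(I1)] internally, $0\ne1$, and $r\vee s=1$ implies that $r=1$ or $s=1$;
\item[(I2)] the functor $(-)^\I$ preserves colimits;
\item[(I3)] $\I\to1$ is a weak equivalence, and the pushout product of a monomorphism with a trivial cofibration is a trivial cofibration.
\end{enumerate}
\end{prob}

\begin{construction}{prob:interval}\label{constr:interval}
For a finite set $c$, let $D(c)_n$ be the De~Morgan algebra generated by $c$ and by the $n$-simplices of $\Delta^1$, subject to the two constant simplices being $0$ and $1$. It is a free De~Morgan algebra, so it satisfies the two conditions in (I1). These algebras form a simplicial set $D(c)$, which is contractible by the homotopy $(x,t)\mapsto x\wedge t$.

Let $\square$ be the simplicial category whose objects are the finite sets, with $\square(c,c')=D(c)^{c'}$. Composition is substitution, leaving the simplices of $\Delta^1$ fixed. Disjoint unions are enriched products in $\square$. All its mapping spaces are contractible, so $\square$ is weakly equivalent to the terminal category.

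Write $\E$ as a left exact localisation of presheaves on a small simplicial category $\C$. The projection $\square\times\C\to\C$ is a weak equivalence of simplicial categories. So $\E$ is also presented by a left exact localisation $\X$ of the injective model structure on simplicial presheaves on $\square\times\C$.

Put $\I(c,d)=D(c)$. Condition (I1) holds because unions and equalisers are computed objectwise and degreewise. We have $X^\I(c,d)=X(c\sqcup1,d)$, which gives (I2). The object $\I$ is objectwise contractible. Products in $\X$ are objectwise homotopy products, and the localisation preserves them. So every functor $X\times-$ preserves weak equivalences, and (I3) follows by two-out-of-three.
\end{construction}

We interpret face formulas in $\Omega$. By (I1), the map $r\mapsto(r=1)$ is a homomorphism of bounded lattices, as the syntax requires. By (I2), the quantifier $\forall i:\I$ distributes over disjunctions, and so agrees with the syntactic quantifier on face formulas.

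\subsection{Universes with composition}\label{ssec:universes}

\begin{lem}\label{lem:fill}
For a fibration $X\to\Delta$, the projection from the object of boxes with a filler to the object of boxes is a trivial fibration.
\end{lem}

\begin{proof}
A lifting problem against a monomorphism $Z'\subseteq Z$ transposes to a lifting problem for $X\to\Delta$. The left-hand map is the pushout product of $Z'\cup Z|_\varphi\subseteq Z$ with $0\colon1\to\I$, which is a trivial cofibration by (I3).
\end{proof}

\begin{lem}\label{lem:Vc}
For $V$ as in Theorem~\ref{thm:shulman}, there is a trivial fibration $V^{\mathrm c}\to V$ such that the lifts of a map $\chi\colon\Delta\to V$ correspond, naturally in $\Delta$, to the composition structures on $\chi^*\tilde V$.
\end{lem}

\begin{proof}
Composition structures on $\chi^*\tilde V$ are the lifts of $\chi^\I\colon\Delta^\I\to V^\I$ to a fixed object over $V^\I$. By (I2), the functor $(-)^\I\colon\X_{/V}\to\X_{/V^\I}$ has a right adjoint. Its value at that object is $V^{\mathrm c}$, as in \cite{LOPS}.

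It remains to extend a composition structure from a subobject $\Delta'$ to $\Delta$. Convert it into a choice of fillers for the boxes over $\Delta'$, extend this choice by Lemma~\ref{lem:fill}, and evaluate at $1$.
\end{proof}

Fix a complete interpretation $F$ of $\HoTT$ in $\E$. By the univalence axiom, each map $F\Tm_i\to F\Ty_i$ is univalent in $\E$. The fibration $q\colon\Ty_i^\flat\to V_i$ of Construction~\ref{constr:strictify} therefore presents a monomorphism. Put
\[
\Ty_i^{\mathrm c}=\Ty_i^\flat\times_{V_i}V_i^{\mathrm c},
\]
and let $\Tm_i^{\mathrm c}$ be the pullback of $\tilde V_i$ to it. This fibration presents $F\Tm_i\to F\Ty_i$ and carries a composition structure. We choose $\kappa_0$ so that $\I$ is $\kappa_0$-small, and $\kappa_{i+1}$ so that $\Ty_i^{\mathrm c}$ is $\kappa_{i+1}$-small.

\begin{lem}\label{lem:code}
Let $X\to\Delta$ be a $\kappa_i$-small fibration with a composition structure, whose image in $\E$ is a pullback of $F\Tm_i\to F\Ty_i$. Then it is a pullback of $\Tm_i^{\mathrm c}\to\Ty_i^{\mathrm c}$, compatibly with the composition structures. Any such square given over a subobject of $\Delta$ extends to $\Delta$.
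\end{lem}

\begin{proof}
Extend the square into $\tilde V_i\to V_i$ by Theorem~\ref{thm:shulman}(1), obtaining $\chi\colon\Delta\to V_i$. The composition structure lifts $\chi$ to $V_i^{\mathrm c}$, and this lift extends the given one. In $\E$, the map $\chi$ factors through the monomorphism $q$. Hence $\chi^*q$ is a trivial fibration, and the given partial lift to $\Ty_i^\flat$ extends too.
\end{proof}

The next lemma supplies the hypotheses of Lemma~\ref{lem:code} for the cubical type formers.

\begin{lem}\label{lem:cubicaltypes}
Let $A\to\Delta$ be a $\kappa_i$-small fibration.
\begin{enumerate}
\item The families $\Path_A$, of maps $\omega\colon\I\to A$ with given endpoints, and $\Id_A$, of pairs $(\omega,\varphi)$ such that $\omega$ is constant on $\varphi$, are $\kappa_i$-small fibrations over $A\times_\Delta A$. In both cases reflexivity is a weak equivalence.
\item Let $\varphi\colon\Delta\to\Omega$, let $T$ be a $\kappa_i$-small fibration over $\Delta|_\varphi$, and let $e\colon T\to A|_{\varphi}$ be a weak equivalence over $\Delta|_\varphi$. Then
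\[
\Glue=\{\,a:A,\ t:\varphi\to T\mid \varphi\text{ implies }e(t)=a\,\}
\]
is a $\kappa_i$-small fibration over $\Delta$, and its projection to $A$ is a weak equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Smallness is clear.

(1) For $\Path_A$ this follows from (I3). The fibre of $\Id_A\to\Path_A$ over $\omega$ consists of the propositions that imply that $\omega$ is constant. Partial elements of it extend, by taking unions, so this map is a trivial fibration.

(2) Let $G'$ be the family of elements $a:A$ equipped, on $\varphi$, with $t:T$ and a path $\omega$ from $a$ to $e(t)$. Over $\Delta|_\varphi$, the map $(a,t,\omega)\mapsto a$ is the mapping path fibration of $e$, so it is trivial. Pushforward along a monomorphism preserves trivial fibrations. Hence the projection $\pi\colon G'\to A$ is a trivial fibration.

Constant paths give a monomorphism $\iota\colon\Glue\to G'$. Each element of $G'$ is a box in $A$, with base $a$ and side $\omega$. By Lemma~\ref{lem:fill} we can choose fillers that are constant on the image of $\iota$. Their values at $1$, paired with $t$, define a retraction $\rho$ of $\iota$ over $\Delta$. So $\Glue\to\Delta$ is a fibration. The fillers also give a homotopy $\pi\simeq\pi\iota\rho$. As $\pi$ is a weak equivalence, $\iota\rho$ is the identity in the homotopy category. Thus $\iota$ and $\pi\iota$ are weak equivalences.
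\end{proof}

\subsection{The model}\label{ssec:model}

\begin{prob}\label{prob:cubical}
Given a complete interpretation $F$ of $\HoTT$ in a Grothendieck $\infty$-topos $\E$, to construct a model of cubical type theory in $\X$ whose restriction to $\HoTT$ is a morphism $G\colon\T_{\HoTT}\to\Xf$ with $\gamma G\simeq F$.
\end{prob}

\begin{construction}{prob:cubical}\label{constr:cubical}
Take $\X$ from Construction~\ref{constr:interval}. Contexts are arbitrary objects of $\X$, types of level $i$ are maps into $\Ty_i^{\mathrm c}$, and terms are lifts to $\Tm_i^{\mathrm c}$. Interval variables are interpreted by products with $\I$, restrictions by subobjects, and systems by gluing along unions. Composition is given by the structure on $\Tm_i^{\mathrm c}$. As in \cite{Voe15}, it remains to give each operation on its generic context. We follow Construction~\ref{constr:strictify}, with $G\Ty_i=\Ty_i^{\mathrm c}$, making the following choices.

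\emph{Natural numbers.} The free algebra $G\mathsf N$ and its recursors are chosen as in Construction~\ref{constr:strictify}. We define a filler for each box $b$ in $G\mathsf N$ by recursion on its base $u_0$, which is an element of a W-type. If $b$ is constantly $0$, prescribe the constant filler. If $b$ is the image of a box $b'$ under $\suc$, then $b'$ is unique and its base is a subtree of $u_0$; prescribe the image of the filler of $b'$. The two cases are disjoint. They define a partial filler, which we extend by Lemma~\ref{lem:fill}. Evaluation at $1$ is a composition structure satisfying (C4).

\emph{Identity types.} Interpret $\Id_i$ as in Lemma~\ref{lem:cubicaltypes}(1), and its recursors by their cubical definitions. Both here and in $F$, the map $\refl$ is an equivalence. The space of algebras with this property is contractible, and so is the space of data for each recursor out of such an algebra. Hence these choices agree with $F$.

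\emph{Path and glue types.} Equip the generic families with the composition structures of (C1), and apply Lemma~\ref{lem:code}. Its hypothesis holds by Lemma~\ref{lem:cubicaltypes}: in $\E$, path types are identity types, and $\Glue$ is equivalent to $A$. Here the witness that $e$ is an equivalence makes $e$ a weak equivalence. Over the subobject where $\varphi$ holds, $\Glue$ is isomorphic to $T$, compatibly with composition by (C2). We choose the square to extend the one given by $T$. Then $\Glue\,[\varphi\mapsto(T,e)]\,A=T$ holds strictly on $\varphi$. The rules for introducing and eliminating paths and glued elements hold by the definitions of these families.

\emph{The type formers of $\HoTT$.} Equip each generic family with the composition structure given by (C1), by (C3), or by the construction above for $\mathsf N$. Apply Lemma~\ref{lem:code}, whose hypothesis is supplied by the corresponding type former of $F$. Since $F\Tm_i\to F\Ty_i$ is univalent, the space of pullback squares from a given map to it is contractible when inhabited. Hence these choices agree with $F$.

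\emph{Function extensionality and univalence.} Interpret these by their cubical proofs. They are sections of maps that are monomorphisms in $\E$, so they agree with $F$.

Every type former has been chosen to classify the composition structure prescribed by its rule. All computation rules for composition therefore hold strictly. By Theorem~\ref{thm:initiality}(1), the entrywise agreement with $F$ gives $\gamma G\simeq F$.
\end{construction}

The object classifiers of $\E$ give a complete interpretation of $\HoTT$ \cite{Shu19}. Thus cubical type theory has a model in every Grothendieck $\infty$-topos, in which the types are the small fibrations equipped with a composition structure. Applying the construction to the syntax itself, we obtain the main result of this section.

\begin{thm}\label{thm:cubical}
Let $\Gamma\vdash A$ be a type of $\HoTT$. If its translation has a term in cubical type theory, then $A$ has a term in $\HoTT$.
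\end{thm}

\begin{proof}
Write $\T=\T_{\HoTT}$ and $p\colon\Gamma.A\to\Gamma$. The theory $\T$ is the syntactic category, by Theorem~\ref{thm:initiality}, and it has path objects, by Example~\ref{eg:paths}. By Lemma~\ref{lem:LT} and Example~\ref{eg:yoneda}, the composite
\[
F\colon\ \T\xrightarrow{\ \ell\ }L\T\xrightarrow{\ y\ }\Psh(L\T)
\]
is a complete interpretation. Apply Construction~\ref{constr:cubical} to it. The cubical term is interpreted as a section of $Gp$. Since $\gamma G\simeq F$, the map $y\ell p$ has a section, and since $y$ is fully faithful, so does $\ell p$. By Lemma~\ref{lem:LT}(1), $p$ has a section.
\end{proof}

\begin{cor}
If two terms of $\HoTT$ have judgementally equal translations in cubical type theory, then $\HoTT$ proves them equal. In particular, if a closed natural number of $\HoTT$ evaluates cubically to a numeral, then $\HoTT$ proves it equal to that numeral.
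\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:cubical} to the identity type.
\end{proof}

\section{Conclusion}

We have shown that the syntax of every admissible signature is initial among coherent models. From this single theorem we obtained internal languages for all $\infty$-type theories, and the conservativity of cubical type theory over homotopy type theory.

We leave the following questions open.
\begin{itemize}
\item Admissibility is sufficient for homotopy initiality, and Example~\ref{eg:lambda} shows that non-overlapping rules alone are not. It would be desirable to prove that non-overlapping rules together with normalisation suffice. This would cover impredicative universes, which our method does not reach.
\item Judgemental equations between types, such as those of cumulativity, should be added to Definition~\ref{def:signature}.
\item Theorem~\ref{thm:cubical} should be extended to cubical higher inductive types. This requires a version of Construction~\ref{constr:free} for constructors with boundaries.
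\item Theorem~\ref{thm:cubical} is a statement about finite derivations, but our proof uses inaccessible cardinals and gives no bound on the size of the term it produces. A direct translation would make it possible to export cubical proofs.
\end{itemize}

\end{document}
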